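\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}

\title{Entropy rigidity for contact Anosov flows without reversibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\varphi$ be a smooth contact Anosov flow that is orbit equivalent to the geodesic flow of a closed negatively curved manifold. We determine when its contact volume is the measure of maximal entropy. This happens exactly when the fundamental group acts smoothly on its sphere at infinity and $\varphi$ is, up to reversal and rescaling of time, the natural flow on $1$-jets of densities over this action. In particular, one of the two invariant foliations is smooth. There is no assumption on dimension, pinching or reversibility. For Riemannian metrics we recover Katok's entropy conjecture, recently proved by OpenAI. In general the conjecture is reduced to a question about smooth group actions on spheres.
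\end{abstract}

\tableofcontents

\section{Introduction}

A flexibility theorem describes the values that a dynamical invariant can take. It leaves open which systems take the extreme values. We study this second half of Katok's program \cite{BKRH} for Lyapunov exponents with respect to the volume and the measure of maximal entropy.

\subsection{Contact Anosov flows and two classes of measures}

Let $V$ be a closed connected manifold of dimension $2n+1$ with a $C^\infty$ (smooth) contact form $\alpha$. Assume that the Reeb field $X$ generates an Anosov flow $\varphi_t$. Then $E=\ker\alpha$ splits as $E^u\oplus E^s$, and both summands are Lagrangian for $\omega=d\alpha$. Let $m$ be the normalized contact volume and $h>0$ the topological entropy. Write $\lambda_{abs}$ and $\lambda_{mme}$ for the sums of the positive Lyapunov exponents of $m$ and of the measure of maximal entropy. Three classical facts relate these numbers.
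\begin{itemize}
\item Pesin's formula and the variational principle give $\lambda_{abs}\le h$.
\item Ruelle's inequality gives $h\le\lambda_{mme}$.
\item The volume is the only equilibrium state of the geometric potential \cite{BR}. So either equality holds if and only if $m$ has maximal entropy.
\end{itemize}
Consequently,
\begin{equation}\label{alternative}
\lambda_{abs}<h<\lambda_{mme}\qquad\text{or}\qquad\lambda_{abs}=h=\lambda_{mme}.
\end{equation}
The same alternative holds for area-preserving Anosov diffeomorphisms of $\mathbb T^2$. There Erchenko \cite{E} realized every pair of positive numbers allowed by the first case, while the second case forces smooth conjugacy to an automorphism.

\begin{question}\label{main question}
For which contact Anosov flows does the second case of \eqref{alternative} hold?
\end{question}

Katok conjectured that among negatively curved Riemannian metrics it holds only for the locally symmetric ones, and proved this for surfaces \cite{Katok}. Foulon \cite{Foulon} answered Question~\ref{main question} for $\dim V=3$. Volume-preserving flows in that dimension are treated in \cite{DSLVY} and \cite{Gogolev}. In higher dimension there were local results of Flaminio \cite{Flaminio} and Humbert \cite{Humbert}, and a recent preprint of OpenAI \cite{OpenAI} proves Katok's conjecture in all dimensions.

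These higher-dimensional results concern Riemannian geodesic flows, which are \emph{reversible}: a diffeomorphism sends $X$ to $-X$ and exchanges $E^u$ with $E^s$. Finsler and magnetic flows usually have no such symmetry.

\subsection{Formulation of the result}

Let $Y$ be a manifold and let $\mathcal D(Y)$ be the space of $1$-jets of positive densities on $Y$. The jet at $y$ of $e^{t(y)}|dy|$ has coordinates $(y,t,p)$ with $p=\partial t/\partial y$. The contact form $dt-p\,dy$ does not depend on the coordinates, so it is preserved by all diffeomorphisms of $Y$. Its Reeb flow multiplies densities by constants. If a group $\Gamma$ of diffeomorphisms of $Y$ acts freely, properly and cocompactly on $\mathcal D(Y)$, we call the induced flow on $\Gamma\backslash\mathcal D(Y)$ the \emph{density flow} of the action.

\begin{thmintro}\label{main theorem}
Let $\varphi$ be a smooth contact Anosov flow that is orbit equivalent to the geodesic flow of a closed negatively curved Riemannian manifold with fundamental group $\Gamma$. The following are equivalent.
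\begin{enumerate}
\item The contact volume is the measure of maximal entropy.
\item The sphere at infinity $\partial\Gamma$ has a $\Gamma$-invariant smooth structure such that, after a constant rescaling of time, $\varphi$ or its inverse is smoothly conjugate to the density flow, with weak stable leaves corresponding to the fibers over $\partial\Gamma$.
\end{enumerate}
In particular, if the contact volume has maximal entropy, then $E^s$ or $E^u$ is smooth.
\end{thmintro}

By structural stability, the hypothesis holds for every Reeb flow that can be joined to such a geodesic flow through Anosov flows. This includes non-reversible Finsler and exact magnetic deformations, whatever their size. The first step of the proof needs no hypothesis on the manifold.

\begin{thmintro}\label{general theorem}
Let $\varphi$ be any smooth contact Anosov flow whose contact volume has maximal entropy. Then either $E^u$ and $E^s$ are smooth, or there are an invariant open set of full measure and a smooth invariant subbundle $D\subsetneq E$ over it such that $D\oplus\R X$ is integrable and $D$ contains its $\omega$-orthogonal $D^\perp$.
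\end{thmintro}

Benoist, Foulon and Labourie \cite{BFL} classified contact Anosov flows with smooth $E^u$ and $E^s$. Up to finite covers and a time change $X/(1+\beta(X))$ with $\beta$ a closed $1$-form, they are smoothly conjugate to locally symmetric geodesic flows. Call such flows \emph{algebraic}. By \cite{BFL} and \cite[\S9]{BCG}, a closed negatively curved manifold whose geodesic flow has smooth $E^u$ and $E^s$ is locally symmetric. In a reversible flow, one bundle is smooth if and only if the other is. Hence Theorem~\ref{main theorem} gives the following, whose last assertion is the theorem of \cite{OpenAI}.

\begin{corintro}
A reversible flow as in Theorem~\ref{main theorem} whose contact volume has maximal entropy is algebraic. If it is the geodesic flow of a negatively curved Riemannian metric, then the metric is locally symmetric.
\end{corintro}

\begin{remark}
We do \emph{not} prove that the flows in Theorem~\ref{main theorem} are algebraic when they are not reversible. The theorem shows that this is equivalent to a positive answer to Question~\ref{remaining} below.
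\end{remark}

\subsection{Outline of the proof}

\begin{itemize}
\item In Section~\ref{section: algebra} we study all smooth relations satisfied by the jets of the stable and unstable leaves and of their Margulis densities. The symmetries of these relations form a transitive Lie algebra of formal vector fields. The entropy hypothesis becomes a trace identity in this algebra.
\item In Section~\ref{section: foliation} we prove Theorem~\ref{general theorem}. If the algebra is finite-dimensional, the trace identity makes the splitting smooth. Otherwise its characteristic variety defines a formal foliation $D$ at almost every point. We show that these formal foliations come from a smooth one on an open set, and give a quantitative criterion for a point to lie in that set.
\item In Section~\ref{section: sphere} we use the sphere at infinity. If $D^\perp$ meets both $E^u$ and $E^s$, we construct large closed quadrilaterals of strong leaves, which is impossible. If $D^\perp$ lies in one of the two bundles, it must be all of it. In both cases the main work is to cross the set where $D$ is not known to be smooth.
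\end{itemize}

Several ideas come from earlier work. The polynomials in Section~\ref{section: polynomials} are a form of non-stationary normal form coordinates \cite{GK,KS}. Detecting rigidity through the jets of one foliation along the other is related to the templates of \cite{TZ}, the matching functions of \cite{GRH} and the expansions of \cite{DSLVY,Gogolev}. Symmetries are obtained from ergodicity as in Gromov's open orbit theorem \cite{Gromov}, which is also the starting point of \cite{BFL}. The resulting algebra is an analogue of Malgrange's Galois groupoid. The use of its characteristic variety goes back to Cartan and Guillemin \cite{Guillemin}. The last step of Lemma~\ref{one-sided} is close to Foulon's theorem on foliations invariant under north--south dynamics \cite{FoulonNS}. Nothing from \cite{OpenAI} is used, and we claim no priority for any method that we may share with it.

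\subsection{Further questions}

\begin{question}\label{remaining}
Let $\Gamma$ be as in Theorem~\ref{main theorem} and act smoothly on $\partial\Gamma$. Suppose that the density flow is defined, is as in the hypothesis of that theorem, and has the fibers over $\partial\Gamma$ as weak stable leaves. Must it be algebraic?
\end{question}

For $n=1$ the answer is positive by \cite{Ghys} or \cite{Foulon}.

\begin{question}
Is $E^s$ or $E^u$ smooth for every flow in Theorem~\ref{general theorem}?
\end{question}

\subsection{Conventions and standard facts}

From now on $m$ has maximal entropy. We write $x_t=\varphi_tx$, and $W^u,W^s$ for strong leaves. A \emph{plaque} is a ball of fixed small radius in a leaf, for an adapted metric scaled so that this radius is $1$. Flow-invariant objects are often viewed on local transversals, which are symplectic and in which stable and unstable plaques meet in single points. The letters $\chi$ and $\Lambda$ denote small and large positive exponents depending only on the flow and on their subscripts. Multiplicative constants may also depend on orders of differentiation. A function is \emph{flat} at $x$ if it is $O(d(\cdot,x)^N)$ for every $N$. We use ergodicity, density and absolute continuity of the foliations without comment, as well as the following facts.

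\begin{enumerate}[label=(F\arabic*)]
\item\label{densities} The logarithmic unstable Jacobian is cohomologous to $h$, because it has the same equilibrium state as a constant. By Liv\v sic regularity \cite{LMM}, there are positive densities $\Omega^u,\Omega^s$ on the strong leaves, smooth along the leaves with continuous jets, such that $\varphi_t^*\Omega^u=e^{ht}\Omega^u$ and $\varphi_t^*\Omega^s=e^{-ht}\Omega^s$.
\item\label{interpolation} On a fixed ball, $\|g\|_{C^j}\le C\|g\|_{C^0}^{1-j/r}\|g\|_{C^r}^{j/r}$. Hence the $C^r$ norm of a product, or of a smooth function, of bounded functions is bounded \emph{linearly} in their $C^r$ norms. Also, if $|g|\le A$ on a $\delta$-dense subset of a ball of radius $C_r\delta$, then on that ball
\begin{equation}\label{net}
|g|\le C_r'\,(A+\delta^r\|D^rg\|_{C^0}).
\end{equation}
\item\label{tame} Fix a smooth linear cocycle. A section over $\varphi_{-t}Q$, where $Q$ is an unstable plaque, that belongs to a bounded set in $C^\infty$ is carried to a section over $Q$ with $C^r$ norm at most $C_re^{\Lambda't}$. Here $\Lambda'$ depends on the cocycle but \emph{not on $r$}, because the derivatives along $Q$ of the successive factors of the cocycle decay geometrically.
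\item\label{journe} (Journ\'e \cite{Journe}.) A function that is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth.
\item\label{escape} For every nonempty open set $U_0$ there is $a>0$ such that, in every unstable plaque, the points whose orbits avoid $U_0$ during $[t/2,t]$ have measure at most $Ce^{-at}$.
\end{enumerate}

\section{Construction I: a Lie algebra of symmetries}\label{section: algebra}

Consider a measurable flow-invariant assignment of a formal distribution $\widehat F_x$ on the transversal at almost every point $x$. Call it \emph{leafwise regular} if, along almost every stable and unstable leaf, its jets agree almost everywhere with smooth functions, and the derivative of the $r$-jet along the leaf is the one prescribed by the $(r+1)$-jet.

\begin{theorem}\label{algebra}
For almost every $x$ there are a closed Lie algebra $\g$ of formal symplectic vector fields on the transversal at $x$, and a linear form $f$ on $\g$, with the following properties. Let $\h\subset\g$ consist of the fields vanishing at $x$, and put $\ell(Y)=-DY(x)$ for $Y\in\h$.
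\begin{enumerate}[label=(\Alph*)]
\item\label{A} The evaluation $\g\to E_x$ is onto, and $f([Y,Y'])=\omega(Y(x),Y'(x))$.
\item\label{B} Some $H\in\h$ is diagonalizable over $\R$ on jets of every order, and $\ell(H)$ has positive eigenvalues on $E^u$ and negative eigenvalues on $E^s$.
\item\label{C} If $Y\in\h$ and $\ell(Y)$ preserves $E^u$ and $E^s$, then $\tr(\ell(Y)|_{E^u})=h f(Y)$.
\item\label{D} If $\ell(\h)$ preserves $E^s$ for almost every $x$, then $E^s$ is smooth along almost every unstable leaf. The same holds with $s$ and $u$ exchanged.
\item\label{E} Let $\widehat F_x$ be a $\g$-invariant formal distribution obtained from $(\g,E^u_x,E^s_x)$ by a rule that commutes with formal symplectomorphisms. Then $\widehat F$ is leafwise regular.
\end{enumerate}
\end{theorem}

\begin{proof}
The algebra is defined in Section~\ref{section: symmetries} from the formal submanifolds of Lemma~\ref{hull}. Properties \ref{A}--\ref{D} are Lemma~\ref{A to D}, and \ref{E} is Lemma~\ref{proof of E}.
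\end{proof}

\subsection{Polynomials in the jets of stable leaves}\label{section: polynomials}

A \emph{weighted leaf} is an $n$-dimensional submanifold of $V$ with a positive density. Its $k$-jet consists of the $k$-jet of the submanifold and the $(k-1)$-jet of the density. These jets form a bundle $\cJ^k$, with $\cJ^0=V$. Let $\Phi_t$ push a weighted leaf forward by $\varphi_t$ and multiply its density by $e^{-ht}$. By \ref{densities}, the jets $j^s(y)$ of $(W^s(y),\Omega^s)$ form a continuous $\Phi_t$-invariant section of $\cJ^k$.

At each $x$ choose uniformly smooth coordinates $(u,s,\tau)$ in which $X=\partial_\tau$ and the strong plaques of $x$ are the $u$-plane and the $s$-plane. A weighted leaf transverse to $\{s=0\}$ is a graph $g(s)=(u(s),\tau(s),\rho(s))$. Here $\rho$ is the logarithm of the density, normalized so that $g=0$ for $W^s(x)$.

The map $T=\Phi_{-1}$ acts triangularly on the Taylor coefficients at $s=0$ of graphs with $\tau(0)=0$. It contracts all of them except $\rho(0)$, to which it adds a smooth function of the others. The coefficients that first appear in $\cJ^k$ are contracted at rate at least $\max(1,k-1)\chi$. So the jets over $W^u(x)$ that are backward asymptotic to $j^s(x)$ form a smooth manifold $\cU^k(x)$. On it $\rho(0)$ is given by a convergent series in the other coefficients, which serve as coordinates. This manifold contains $j^s(W^u(x))$ and is nowhere tangent to the rescaling of the density. On bounded sets,
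\begin{equation}\label{contraction}
\|T^t\|_{C^r}\le C_{r,k}\,e^{-\chi t}.
\end{equation}
In particular $j^s$ is H\"older along unstable leaves.

Apply the Oseledets theorem to jets of functions on $\cU^k(x)$ at $j^s(x)$. A formal function $p$ has \emph{weight} $w$ if its jets lie in the Oseledets spaces where $p\circ T^t$ has size $e^{-wt+o(t)}$. Weights add under products, so there are homogeneous formal coordinates. Functions vanishing to order $N$ have only weights at least $N\chi$.

Call a smooth function $P$ on $\cU^k(x)$ a \emph{polynomial} if, for some $w$ and all $r$, we have $\|P\circ\Phi_t\|_{C^r}=O(e^{wt})$ on bounded sets of $\cU^k(x_{-t})$. This notion depends only on the leaf $W^u(x)$.

\begin{lemma}\label{polynomials}
For almost every $x$, the Taylor series at $j^s(x)$ identifies the polynomials with the finite sums of homogeneous formal functions. If $F$ is smooth and $\pi_wF$ is the polynomial given by its terms of weight at most $w$, then on bounded sets
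\begin{equation}\label{taylor}
|(F-\pi_wF)\circ T^t|\le C(x)\,e^{-wt}\|F\|_{C^N}.
\end{equation}
Here $C(x)$ is measurable, and $N$ depends on $w$ but not on $k$.
\end{lemma}

\begin{proof}
Take $N$ with $N\chi>w+1$. Let $p$ have weight $w$, and let $p_t$ be the ordinary Taylor polynomial of degree less than $N$ of $p\circ\Phi_t$ at $x_{-t}$. Its norm is $O(e^{(w+\eps)t})$. The function $p_{t+1}\circ T-p_t$ vanishes to order $N$. By \eqref{contraction}, its composition with $T^t$ is $O(e^{(w+\eps-N\chi)t})$ in every $C^r$. So $p_t\circ T^t$ converges to a function $P$, and the same sum started at time $t$ shows that $P\circ\Phi_t=O(e^{(w+\eps)t})$.

A polynomial with this growth has only weights at most $w$ in its Taylor series. Since $P-p$ vanishes to order $N$, the Taylor series of $P$ is $p$. A polynomial with this growth that vanishes to order $N$ is zero, as one sees by writing it as $(P\circ\Phi_t)\circ T^t$.

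Now let $G=F-\pi_wF$, and let $Q_t$ be the Taylor polynomial of degree less than $N$ of $G\circ T^t$. Then $\|Q_t\|\le C(x)e^{-w't}\|F\|_{C^N}$ for some $w'>w$. In the identity
\[
G\circ T^t=Q_t+(G-Q_0)\circ T^t+\sum_{i<t}(Q_i\circ T-Q_{i+1})\circ T^{t-i-1}
\]
the $i$-th term of the sum is $O(e^{-w'i-N\chi(t-i)})$. This gives \eqref{taylor}.
\end{proof}

Let $\cA^k$ be the algebra of functions $P\circ j^s$ on $W^u(x)$, with $P$ a polynomial on $\cU^k(x)$, and let $\cA=\bigcup_k\cA^k$. The kernel of $P\mapsto P\circ j^s$ is measurable and invariant, so it splits along the Oseledets spaces. Thus $\cA^k$ is graded by weight. Let $Z^k(x)\subset\cU^k(x)$ be the zero set of the kernel.

\begin{lemma}\label{free}
For almost every $x$ there are algebraically independent homogeneous elements $z_1,z_2,\dots$ such that $\cA^k=\R[z_1,\dots,z_{d_k}]$. Only finitely many have weight below a given bound. Near $j^s(x)$, the set $Z^k(x)$ is a manifold with coordinates $z_1,\dots,z_{d_k}$, and $Z^0(x)=W^u(x)$.
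\end{lemma}

\begin{proof}
The algebras $\cA^k\subset\cA^{k+1}$ are reduced and finitely generated, they depend only on the leaf, and the points of the leaf are Zariski dense in their spectra. By generic smoothness, on a nonempty open subset of the leaf both spectra are nonsingular and the map between them is a submersion. This property is flow-invariant, so it holds at almost every point. A positively graded algebra that is nonsingular at the origin is a polynomial algebra, and submersivity lets us extend a system of generators from one level to the next. Generators that are new at level $k+1$ have weight at least $k\chi$.
\end{proof}

The numbers $d_k$ are constant by ergodicity. Let $B_t$ be the image under $\varphi_{-t}$ of the unstable plaque at $x_t$. An element of $\cA$ that vanishes on $B_0$ is zero. Indeed, the dimension of the space of such elements with weights at most $w$ is monotone along orbits, hence constant, so they vanish on every $B_{-t}$. The supremum over $B_0$ is therefore a measurable norm. By the Oseledets theorem, the components $P_v$ of weight $v$ of any $P\in\cA$ with weights at most $w$ satisfy
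\begin{equation}\label{components}
\|P_v\|\le Ce^{(v+\eps)t}\sup_{B_t}|P|,\qquad \sup_{B_t}|P_v|\le Ce^{-(v-\eps)t}\|P_v\|.
\end{equation}
This holds along the return times $t$ to a set of positive measure, and the ratios of consecutive return times tend to $1$.

Say that a function on $W^u(x)$ has \emph{expansion} $\sum c_\beta z^\beta$ if its difference from the sum of the terms of weight at most $w$ is $O(d(\cdot,x)^N)$, where $N\to\infty$ as $w\to\infty$. Expansions are unique by \eqref{components}. They can be substituted into smooth functions and used in the implicit function theorem. We will often use the following case of uniqueness:
\begin{equation}\label{no relations}
\text{if $F$ is smooth on $Z^k(x)$ and $F\circ j^s$ is flat at $x$, then $F$ is flat at $j^s(x)$.}
\end{equation}

\begin{lemma}\label{expansion}
For almost every $x$, the weighted stable leaf $g_y$ through $y\in W^u(x)$ has an expansion $\sum z(y)^\beta g_\beta(s)$ with smooth coefficients $g_\beta$. It is valid in every $C^r$ norm on $|s|\le1$.
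\end{lemma}

\begin{proof}
Fix $r$ and $w$, and take $N$ from Lemma~\ref{polynomials}. Let $y\in B_t$. For a large constant $L$, choose $t'\in[t/2L,t/L]$ such that the constant $C(x_{t'})$ in \eqref{taylor} is bounded.

At time $t'$ only the part $|s|\le Ce^{-\chi t'}$ of the leaf of $y_{t'}$ matters. Replace it by the Taylor polynomial given by its $k$-jet, and pull back. In $C^r$ this gives
\[
g_y=F(j^s(y_{t'}))+O(e^{(\Lambda-k\chi)t'}).
\]
Here $F$ takes values in $C^r$, is defined on the ball of radius $e^{-\Lambda t'}$ in $\cU^k(x_{t'})$, and has $C^N$ norm $O(e^{\Lambda t'})$. The exponent $\Lambda=\Lambda_{r,N}$ only measures finitely many derivatives of $\varphi_{\pm t'}$, so it does not depend on $k$.

The jet $j^s(y_{t'})$ lies in the image of a bounded set under $T^{t-t'}$. So we may replace $F$ by its Taylor polynomial and apply \eqref{taylor} at $x_{t'}$. Choosing first $L$ and then $k$ large, we obtain $P_t\in\cA\otimes C^r$, with weights at most $w$, such that on $B_t$
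\[
\|g_y-P_t(y)\|_{C^r}\le Ce^{\Lambda t'-w(t-t')}+Ce^{(\Lambda-k\chi)t'}\le Ce^{-(w-1)t}.
\]
For consecutive return times $t<t^+$, \eqref{components} bounds the component of weight $v$ of $P_{t^+}-P_t$ by $Ce^{(v-w+2)t}$. Hence the components with $v\le w-3$ converge, and the others are $O(e^{(v-w+4)t})$. If $P$ is the sum of the limits, then $g_y-P(y)=O(e^{-(w-5)t})$ on $B_t$. The set $B_t$ contains a ball of radius $e^{-\Lambda t}$ with $\Lambda$ independent of $w$, and the lemma follows.
\end{proof}

\subsection{Smooth relations between the jets}

\begin{lemma}\label{hull}
For almost every $x$, the formal functions $F$ on $\cJ^k$ at $j^s(x)$ for which $F\circ j^s$ is flat at $x$ in $V$ form the ideal of a formal submanifold $\cZ^{s,k}_x$. Its tangent space is the direct sum of $TZ^k(x)$ and the tangent space to the graph of $j^s$ over the weak stable leaf. Moreover:
\begin{enumerate}
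\item\label{along stable} For $y\in W^s(x)$ near $x$, the $\cZ^{s,k}_y$ are the Taylor series of one smooth submanifold.
\item\label{along unstable} For every $N$ there are $K$ and a smooth map $\theta$ from a neighborhood of $j^s(x)$ in $Z^K(x)$ to $N$-jets of submanifolds of $\cJ^k$, such that $\theta(j^s(y))$ is the $N$-jet of $\cZ^{s,k}_y$ for almost every $y\in W^u(x)$ near $x$. To first order at $j^s(x)$, $\theta(z)$ is the $N$-jet of $\cZ^{s,k}_x$ at the projection of $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Psi(z,s,\tau)$ be the image under $\Phi_\tau$ of the $k$-jet at $s$ of $\sum z^\beta g_\beta$. It is formal in $z$ and smooth in $(s,\tau)$. The function $F\circ j^s$ is uniformly smooth along weak stable leaves. So it is flat at a point $(0,s_0,0)$ if and only if its Taylor coefficients in $(s-s_0,\tau)$ are flat on $W^u(x)$. This means that $F\circ\Psi$ vanishes as a formal series at $(0,s_0,0)$.

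The map $\Psi$ is an immersion in the variables $z_1,\dots,z_{d_k},s,\tau$ at the origin. We claim that all minors $\mu(z,s)$ of order $d_k+n+2$ of its differential vanish. We may ignore $\tau$ by equivariance.

Take a typical $y=(0,s_0,0)\in W^s(x)$. The weak stable leaves meet $W^u(y)$ at parameters with expansions $s_y(z),\tau_y(z)$, where $s_y(0)=s_0$. Their jets there lie in $Z^k(y)$, which has dimension $d_k$. By uniqueness of expansions, the formal map $\Psi(z,s_y(z),\tau_y(z))$ takes values in $Z^k(y)$, so its rank is at most $d_k$. Therefore $\mu(z,s_y(z))=0$. If $\mu\ne0$, its terms of lowest weight in $z$ have coefficients vanishing at almost every $s_0$, which is absurd. This proves the claim.

By the formal rank theorem, the image of $\Psi$ is a graph of dimension $d_k+n+1$ that is formal transversally and smooth in $(s,\tau)$. With Borel's lemma this proves the first assertions and (\ref{along stable}).

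For (\ref{along unstable}) take $K=k+N+1$. Define $\Psi_K$ as we defined $\Psi$, using the Taylor polynomial of the leaf given by $z\in Z^K(x)$. This is an actual smooth map. Let $\theta(z)$ be the $N$-jet of the submanifold swept out by $\Psi_K$ when $z_1,\dots,z_{d_k},s,\tau$ vary from $(z,0,0)$. By \eqref{no relations} at a typical nearby point $y$, the map $\Psi_K$ takes values in $\cZ^{s,k}_y$ up to order $N+1$ at $(j^s(y),0,0)$. Since the dimensions agree, both assertions follow.
\end{proof}

\subsection{The symmetries}\label{section: symmetries}

Define $\cZ^{u,k}_x$ in the same way from $(W^u,\Omega^u)$. Let $\theta_N(x)$ be the collection of $N$-jets of all $\cZ^{s,k}_x$ and $\cZ^{u,k}_x$ with $k\le N$. Combining Lemma~\ref{hull}(\ref{along unstable}) with the unstable version of Lemma~\ref{hull}(\ref{along stable}), we get a smooth map $\theta$ on some $Z^K(x)$ with $\theta\circ j^s=\theta_N$ almost everywhere near $x$. To first order, $\theta$ is obtained by moving the base points inside the fixed formal submanifolds at $x$.

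An \emph{isomorphism of order $N$} from $x$ to $y$ is a formal $\alpha$-preserving map that, together with constant rescalings of the two densities, sends $\theta_N(x)$ to $\theta_N(y)$. An \emph{isomorphism} is a map that is an isomorphism of every order. Translations in a Darboux chart move every base point to the origin. The isomorphism classes of order $N$ are then the orbits of a semialgebraic group action, so they are locally closed submanifolds. Since $\varphi_t$ is an isomorphism, ergodicity shows that $\theta_N$ lies almost everywhere in one orbit $\mathcal O_N$.

The $r$-jets of automorphisms of order $N$ form a decreasing sequence of semialgebraic groups, which stabilizes. The same follows for their cosets. Lifting successively in $r$ gives:
\begin{equation}\label{stabilization}
\text{for $N\ge N(r)$, each isomorphism of order $N$ has the $r$-jet of an isomorphism.}
\end{equation}

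Let $\mathbf e$ be the vector field on $\cJ^k$ that rescales densities. Let $\mathfrak L$ consist of the formal vector fields $Y$ on $V$ at $x$ that preserve $\alpha$ and for which there are constants $c(Y),c'(Y)$ with the following property: for every $k$, the prolongation of $Y$ plus $c(Y)\mathbf e$ is tangent to $\cZ^{s,k}_x$, and the prolongation plus $c'(Y)\mathbf e$ is tangent to $\cZ^{u,k}_x$.

The constants are unique, since $\mathbf e$ is not tangent to these submanifolds. Thus $\mathfrak L$ is a closed Lie algebra, $c$ vanishes on commutators, and $X$ is a central element with $c(X)=-h$. Put
\[
\g=\ker c,\qquad f(Y)=\alpha_x(Y).
\]
Projection along the flow identifies $\g\cong\mathfrak L/\R X$ with an algebra of symplectic fields on the transversal.

\begin{lemma}\label{A to D}
Properties \ref{A}--\ref{D} hold.
\end{lemma}

\begin{proof}
Local equations of $\mathcal O_N$, composed with $\theta$, vanish on $j^s(W^u(x))$ near $x$. By \eqref{no relations}, the differential of $\theta$ at $j^s(x)$ is tangent to $\mathcal O_N$. So, along any curve in $Z^K(x)$, the structure is carried to first order by a path of isomorphisms of order $N$. By the first-order description of $\theta$, the generator of this path is tangent to order $N-1$ to the formal submanifolds at $x$, and it induces the velocity of the curve.

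For each $r$, the spaces of $r$-jets of such approximate symmetries decrease with $N$ and stabilize. So for large $N$ they are $r$-jets of elements of $\mathfrak L$. As $Z^K\to Z^k$ is a submersion, \emph{every tangent vector to $Z^k(x)$ at $j^s(x)$ is induced by an element of $\mathfrak L$}. The same holds with $s$ and $u$ exchanged. The case $k=0$ gives the surjectivity in \ref{A}. The formula in \ref{A} holds for any two fields preserving $\alpha$.

If $\ell(\h)$ preserves $E^s$, then an element of $\mathfrak L$ vanishing at $x$ induces a multiple of $\mathbf e$ at $j^s(x)\in\cJ^1$, and hence induces zero. So $Z^1(x)\to W^u(x)$ is a local diffeomorphism, and $E^s$ is smooth along $W^u(x)$ near $x$. Backward recurrence extends this to the whole leaf. This proves \ref{D}.

Let $Y$ be as in \ref{C}. The field $Y-f(Y)X$ vanishes at $x$, and $c(Y-f(Y)X)=hf(Y)$. Its prolongation at $j^s(x)\in\cJ^1$ equals $-\tr(DY|_{E^s})\,\mathbf e$. Hence $hf(Y)=\tr(DY|_{E^s})=\tr(\ell(Y)|_{E^u})$.

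Finally, by recurrence and \eqref{stabilization}, there are arbitrarily large $t$ and isomorphisms $\kappa$ from $x_t$ to $x$ with $D\kappa^{\pm1}$ bounded. Then $\kappa\circ\varphi_t$ is an automorphism that expands $E^u$ and contracts $E^s$. On jets of each order the automorphisms form a semialgebraic group. Such a group contains the one-parameter group through the hyperbolic Jordan component of each of its elements. These one-parameter groups are compatible, so they have a generator in $\mathfrak L$. Changing its sign and adding a multiple of $X$ gives $H$ as in \ref{B}.
\end{proof}

\begin{lemma}\label{proof of E}
Property \ref{E} holds.
\end{lemma}

\begin{proof}
By \eqref{stabilization}, for large $N$ the $r$-jet of $\widehat F_y$ is an equivariant, hence smooth, function of $\theta_N(y)\in\mathcal O_N$. Compose this function with $\theta$ and a local retraction onto $\mathcal O_N$. We get a smooth function $\Theta_r$ on $Z^K(x)$ near $j^s(x)$ such that $\Theta_r(j^s(y))$ is the $r$-jet of $\widehat F_y$ for almost every $y$.

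Let $a$ be coordinates on $W^u(x)$, completed to coordinates on $Z^K(x)$. The generators in the proof of Lemma~\ref{A to D} agree to order $r+1$ with elements of $\mathfrak L$, and these preserve $\widehat F_x$. Hence
\[
d\Theta_r=\Theta_{r+1}\cdot da\quad\text{at }j^s(x),
\]
where the right side denotes the derivative prescribed by the $(r+1)$-jet. By \eqref{no relations}, the functions $\Theta_r$ built from two nearby base points have the same Taylor series on the graph of $j^s$. So this identity holds on that graph near $x$, and by \eqref{no relations} again it holds there to infinite order.

Integrate it along segments in $Z^K(x)$ and use that $j^s$ is H\"older. We find that $\Theta_r\circ j^s$ is $C^1$ near $x$, with the prescribed derivative. Backward recurrence extends this to the whole leaf, for every $r$. Stable leaves are treated in the same way.
\end{proof}

\section{Construction II: an invariant foliation}\label{section: foliation}

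Let $D$ be a foliation of a symplectic manifold with $I=D^\perp\subset D$. Its local first integrals $y$ Poisson commute, and their Hamiltonian fields $X_y$ span $I$. So $I$ is integrable, and its leaves carry a flat torsion-free connection for which all $X_y$ are parallel. The following theorem contains Theorem~\ref{general theorem}.

\begin{theorem}\label{foliation}
Either $E^u$ and $E^s$ are smooth, or there are an invariant open set $U$ of full measure and a smooth invariant subbundle $D\subsetneq E$ over $U$, integrable on transversals, such that $I=D^\perp\subset D$ and $I=(I\cap E^u)\oplus(I\cap E^s)$.

If both summands are nonzero then, after reversing time if necessary, there are smooth invariant subbundles $J\subset B\subset I$ over $U$, parallel along the leaves of $I$, with
\begin{equation}\label{JB}
0\ne J\subset E^s,\qquad B=J\oplus(B\cap E^u),\qquad B\cap E^u\ne0.
\end{equation}
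\end{theorem}

\begin{proof}
The algebras $\g$ at almost all points are isomorphic. If they are finite-dimensional, apply Lemma~\ref{finite}, Theorem~\ref{algebra}\ref{D} and Lemma~\ref{smoothing}. Otherwise Lemmas~\ref{infinite} and~\ref{sub-bundles} give formal distributions with the stated properties. They are leafwise regular by Theorem~\ref{algebra}\ref{E}. By Proposition~\ref{criterion}, they are almost everywhere the Taylor series of smooth distributions on a nonempty invariant open set. The stated properties hold almost everywhere on this set, and so everywhere on it by continuity.
\end{proof}

\begin{lemma}\label{smoothing}
If $E^s$ is smooth along almost every unstable leaf, then it is smooth.
\end{lemma}

\begin{proof}
Let $\pi$ be the projection onto $E^s$ along $E^u\oplus\R X$. It is continuous and invariant. Let $A(x)$ be the supremum of $|D^r\pi|$ on the unstable plaque at $x$. Invariance gives
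\[
A(x_t)\le Ce^{(\Lambda-r\chi)t}A(x)+C_t\|\pi\|_{C^{r-1}},
\]
where the last norm is taken on the plaque at $x$. For large $r$ and then large $t$, \ref{interpolation} yields $A(x_t)\le\frac12A(x)+C$. By recurrence, $A\le2C$ almost everywhere. By continuity, $\pi$ is uniformly smooth along all unstable leaves. Since $E^s$ is uniformly smooth along weak stable leaves, \ref{journe} finishes the proof.
\end{proof}

\subsection{The formal foliation}

In this subsection weights are eigenvalues of $H$. We write $E$ for $E_x$ and put $\mathfrak l=\ell(\h)$. We use Mostow's theorem \cite{Mostow} that a finite-dimensional real Lie algebra has a Levi subalgebra invariant under a given semisimple derivation.

\begin{lemma}\label{levi}
Every semisimple subalgebra of $\mathfrak l$ normalized by $\ell(H)$ preserves $E^u$ and $E^s$.
\end{lemma}

\begin{proof}
This is clear for elements of weight zero. An element $e$ of weight $w\ne0$ lies in an $\mathfrak{sl}_2$-triple $(e,k,e')$ with $k$ of weight $0$ and $e'$ of weight $-w$. Lift $e$ and $e'$ to $\h$. The form $f$ vanishes on the bracket of the lifts by \ref{A}, so $\tr(k|_{E^u})=0$ by \ref{C}.

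The operator $\ell(H)-\frac w2k$ commutes with the triple. So $E$ is a sum of irreducible $\mathfrak{sl}_2$-modules, on each of which $\ell(H)$ is a constant plus $\frac w2k$. If $w>0$, then $E^u$ meets each module in the span of the eigenvectors of $k$ above some threshold. The trace of $k$ on such a span is positive unless the span is zero or everything. Hence each module lies in $E^u$ or in $E^s$, and $e$ preserves both. The case $w<0$ is the same.
\end{proof}

\begin{lemma}\label{finite}
If $\g$ is finite-dimensional, then $\mathfrak l$ preserves $E^u$ and $E^s$.
\end{lemma}

\begin{proof}
The zero weight space $\g_0$ lies in $\h$, since $\ell(H)$ is invertible. Suppose that $\mathfrak a\ne0$ is an abelian ideal. By transitivity it is not contained in $\h$, so it contains a weight vector $e$ with $e(x)\ne0$. Choose $e'\in\g$ of opposite weight with $\omega(e(x),e'(x))\ne0$. Then $k=[e,e']$ lies in $\mathfrak a\cap\g_0$, and $f(k)\ne0$. But $(\operatorname{ad}k)^2=0$, so $\ell(k)$ has trace zero on $E^u$. This contradicts \ref{C}, because $h\ne0$. Hence $\g$ is semisimple.

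Let $F$ be dual to $f$ under the Killing form. By \ref{A}, $\h$ is the centralizer of $F$. So $F$ lies in the center of $\g_0$ and is semisimple, and $\h$ is reductive. The center of $\h$ commutes with $H$, and Lemma~\ref{levi} applies to the image of its derived algebra.
\end{proof}

\begin{lemma}\label{infinite}
If $\g$ is infinite-dimensional, it canonically determines an invariant formal foliation $D\ne E$ with $D^\perp\subset D$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the space of formal Hamiltonians of elements of $\g$, constants included. The space $\gr\mathcal K\subset\operatorname{Sym}E^*$ of their lowest order terms is closed under Poisson brackets. By transitivity it is closed under differentiation. So it is the annihilator of a homogeneous ideal $\mathfrak b\subset\operatorname{Sym}E$ of infinite codimension. The complex zero set of $\mathfrak b$ is
\[
\Xi=\{\zeta\in E^*_{\mathbb C}:\ \zeta^k\in(\gr\mathcal K)_{\mathbb C}\text{ for all }k\}\ne\{0\}.
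\]

Any two elements $\zeta,\zeta'$ of $\Xi$ are $\omega$-orthogonal. Otherwise $\zeta^2$ and $\zeta'^2$ generate a copy of $\mathfrak{sl}_2$ in $\mathfrak l_{\mathbb C}$. By Malcev's theorem and Lemma~\ref{levi}, this copy is conjugate to an algebra preserving two transverse Lagrangians. Every element of such an algebra has even rank, whereas $\zeta^2$ acts with rank one. Hence the annihilator $D_0\subsetneq E$ of $\Xi$ contains $D_0^\perp$.

To integrate $D_0$ we use Gabber's theorem \cite{Gabber}. It applies to a filtered ring whose graded ring is a commutative Noetherian $\mathbb Q$-algebra, and says that for every left ideal the radical of its ideal of symbols is closed under the Poisson bracket. Apply it to the differential operators with formal coefficients that annihilate $\mathcal K$. The linear elements of the radical form an involutive $\g$-invariant module $D$ of formal vector fields.

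It remains to see that $D$ is a distribution with fiber $D_0$. Choose $Y_i\in\g$ whose values form a basis of $E$. The maps $\exp(\sum a_iY_i)$, with formal parameters $a_i$, trivialize all jet and tensor modules. By Taylor's formula in $a$ and Nakayama's lemma, every $\g$-invariant submodule is constant in this trivialization. Applied to the span of the $k$-jets of $\mathcal K$, this shows that the symbol ideal is constant with fiber $\mathfrak b$. Its radical is then constant with fiber $\sqrt{\mathfrak b}$, whose linear part is $D_0$.
\end{proof}

The fiber $I_0=D_0^\perp$ is invariant under $\ell(H)$, so it splits along $E^u\oplus E^s$.

\begin{lemma}\label{sub-bundles}
Suppose that $I_0$ meets both $E^u$ and $E^s$ nontrivially. Then, after reversing time if necessary, $(\g,E^u,E^s)$ canonically determines invariant formal distributions $J\subset B\subset I$ that are parallel along $I$ and satisfy \eqref{JB} at $x$.
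\end{lemma}

\begin{proof}
The fields $Y\in\g$ with $Y(x)\in I_0$ act on the formal leaf of $I$ through $x$ by affine vector fields. Let $\mathfrak a$ be the resulting algebra, and view $I_0$ as an $\mathfrak a$-module through linear parts. We claim that on each irreducible subquotient of $I_0$ all weights have the same sign.

Take a Levi subalgebra $\mathfrak s\subset\mathfrak a$ normalized by $H$. By Whitehead's lemma its fixed points form a nonempty affine subspace. This subspace is invariant under the invertible linear field $H$, so it contains the origin. Thus $\mathfrak s$ lies in the image of $\mathfrak l$. It is the image of an $H$-invariant Levi subalgebra of its preimage, so by Lemma~\ref{levi} it preserves $I_0\cap E^u$ and $I_0\cap E^s$. On an irreducible module the radical of $\mathfrak a$ commutes with all of $\mathfrak a$, and in particular with $H$. So the sum of the positive weight spaces is a submodule, which proves the claim.

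Reversing time if necessary, the largest submodule $J_0$ contained in $E^s$ is nonzero. By the claim, every minimal submodule of $I_0/J_0$ has positive weights. Let $B_0/J_0\ne0$ be the largest submodule with positive weights. The spaces $J_0$ and $B_0$ are $\h$-invariant, so they extend to $\g$-invariant distributions. Since $\mathfrak a$ is transitive and its linear parts preserve $J_0$ and $B_0$, these distributions are parallel along the leaf through $x$. By transitivity of $\g$ they are parallel along all leaves.
\end{proof}

\subsection{From formal distributions to smooth ones}

Let $\widehat F$ be leafwise regular. Let $U$ be the set of points near which it agrees almost everywhere with the Taylor series of a smooth distribution. This set is open and invariant. Fix a compact set $U_1\subset U$, possibly empty.

Fix large relatively compact open pieces $P^u$ and $P^s$ of a weak unstable and a weak stable leaf. By Fubini's theorem we can choose the two leaves so that $\widehat F$ extends smoothly along them, and so that these extensions agree with each other at all intersections and with the smooth distribution on $U$. We also require that the extension along almost every unstable leaf agrees with the one along the leaf of $P^s$ at all intersections.

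An unstable plaque is \emph{$t$-good} if $\varphi_{-\tau}$ maps it into $P^u$ or into $U_1$ for some $\tau\in[0,t]$. Good stable plaques are defined symmetrically. The field $\widehat F$ is defined at every point of a good plaque, and the definitions agree at crossings. Since leaves are dense, for large $t$ the $t$-good plaques of either kind cross each plaque of the other kind in an $e^{-\chi t}$-dense set.

\begin{proposition}\label{criterion}
For every $\eps>0$ there are $N_0$ and $t_0$ with the following property. If $t\ge t_0$, the point $y$ lies on a $t$-good unstable plaque, and the $N_0$-jet of $\widehat F_y$ has size at most $e^t$, then the ball of radius $e^{-\eps t}$ about $y$ lies in $U$. In particular $U$ contains $P^u$ and is nonempty.
\end{proposition}

\begin{proof}
We may assume that $\eps<\chi/4$. By the Pl\"ucker embedding we treat $\widehat F$ as a line field in a vector bundle. In a trivialization near $y$, write it as $g=v/v_1$, where $v$ spans the line and $v_1$ is a coordinate of $v$ of largest modulus at $y$. Let $g^{(j)}$ be the $j$-jet of $g$, transversal derivatives included.

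\emph{Step 1: no poles near a point with a controlled jet.} We claim that for every $\kappa>0$ there is $N(\kappa)$ with the following property. If $|g^{(N)}(p)|\le e^{2t}$ at a point $p$ of a $t$-good plaque, with $t$ large, then on the ball of radius $\rho=e^{-\kappa t}$ about $p$ in the plaque,
\begin{equation}\label{no poles}
|D^rg^{(j)}|\le C_{r,j}\,e^{\Lambda_jt}\rho^{-r}\qquad\text{for all }r,j.
\end{equation}

By \ref{tame} we can choose $v$, and a covector field $\lambda$ along the plaque with $\lambda(v)=1$, so that $\lambda$ and the $j$-jet of $v$ have $C^r$ norms $O(e^{\Lambda_jt})$. Let $\tilde g$ be the Taylor polynomial of order $N$ of $g$ at $p$ along the plaque, and put
\[
b=\lambda(v-v_1\tilde g)=1-v_1\lambda(\tilde g).
\]
All $C^r$ norms of $b$ are $O(e^{\Lambda t})$, and $b$ vanishes to order $N$ at $p$. So $|b|\le\frac12$ on the ball if $N$ is large. Now $1/v_1=\lambda(\tilde g)/(1-b)$, and \eqref{no poles} follows from \ref{interpolation} on the rescaled ball.

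\emph{Step 2: the first scale.} Fix $N\ge N(\chi/4)$. Apply Step 1 with $\kappa=\eps/4$. On a ball of radius $\rho^2$, the Taylor remainder of order $r$ of $g^{(j)}$ is $O(e^{\Lambda_jt}\rho^r)$, which is small for large $r$. So a bound $Ce^t$ on a long enough jet at the center gives a bound $C'e^t$ on any prescribed jet throughout this ball. Use this first on the plaque through $y$, and then on the $t$-good stable plaques that cross it. If $N_0$ is large, we get $|g^{(N)}|\le Ce^t$ on all $t$-good stable plaques in the ball of radius $2e^{-\eps t}$ about $y$.

\emph{Step 3: all scales.} Let $t_i=2^it$ and $\delta_i=e^{-\chi t_i}$. Suppose that $|g^{(N)}|\le A_i\le e^{2t_{i+1}}$ on the $t_i$-good plaques of one kind. They cross a $t_{i+1}$-good plaque of the other kind in a $\delta_i$-dense set. Step 1 applies at each crossing, with $\rho=\delta_i^{1/2}$. Then \eqref{net}, with $r$ large and fixed, gives the bound $A_{i+1}=C(A_i+1)$ on this plaque. Each step shrinks the ball about $y$ by $C\delta_i$, and the total loss is much smaller than $e^{-\eps t}$.

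In particular \eqref{no poles} holds on all these plaques. So the same induction applies to each $g^{(j)}$, starting from a large enough $i$. We conclude that $|g^{(j)}|\le C_j\,t_i^{C_j}$ on all $t_i$-good plaques in the ball of radius $e^{-\eps t}$, with constants that may now depend on $t$.

\emph{Step 4: smoothness.} A point of a $t_i$-good plaque lies within $\delta_{i-1}$ of a crossing with a $t_{i-1}$-good one. So two points of good plaques at a small distance $d$ can be joined by a path in good plaques that uses only levels $i$ with $\delta_i\le d$, and has length at most $C\min(d,\delta_{i-1})$ at level $i$. Integrating $g^{(j+1)}$ along this path shows that $g^{(j)}$ changes by at most $Cd|\log d|^C$.

Thus all $g^{(j)}$ extend continuously to the ball. Integrating once more along the same paths shows that $g^{(j)}$ is differentiable, with derivative given by $g^{(j+1)}$. So $g$ extends smoothly. On almost every unstable plaque its Taylor series agrees with $\widehat F$ at the dense set of crossings with the preimages of $P^s$, and hence everywhere. Therefore the ball lies in $U$.
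\end{proof}

\section{The foliation and the sphere at infinity}\label{section: sphere}

Now let $\varphi$ be as in Theorem~\ref{main theorem}. Let $\widetilde V$ be the $\Gamma$-cover that corresponds to the unit tangent bundle of the universal cover. Its orbits are the pairs $(\xi,\eta)$ of distinct points of $\partial\Gamma$, where $\xi$ is the forward endpoint. The map $\xi$ identifies a strong unstable leaf with $\partial\Gamma\setminus\{\eta\}$. These statements are symmetric under reversal of time. We take for $U$ the largest open set on which the distributions of Theorem~\ref{foliation} are smooth, and use the same letter for its lift.

\begin{proof}[Proof of Theorem~\ref{main theorem}]
Assume (1). We first show that $E^s$ or $E^u$ is smooth. In the second case of Theorem~\ref{foliation}, Lemma~\ref{two-sided} shows that $I\subset E^s$, after reversing time if necessary. Lemma~\ref{one-sided} then gives $D=E^s$ on $U$. Almost every unstable leaf lies in $U$ by recurrence, so $E^s$ is smooth by Lemma~\ref{smoothing}.

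We may thus assume that the weak stable foliation is smooth. Its leaf space $\partial\Gamma$ gets a $\Gamma$-invariant smooth structure, with local coordinates $y$. The density $\Omega^u_x$ projects to a density $e^{t(x)}|dy|$ at $\xi(x)$, and $Xt=h$. For two points of a strong stable leaf, the ratio of these densities is flow-invariant and tends to $1$ in forward time. So $t$ is constant on strong stable leaves, and it is smooth by \ref{journe}.

The form $h\alpha-dt$ vanishes on weak stable leaves, so $h\alpha=dt-p\,dy$ for smooth functions $p$. We obtain an equivariant map $(y,t,p)\colon\widetilde V\to\mathcal D(\partial\Gamma)$. It is a local diffeomorphism, since $\alpha$ is a contact form. On each strong stable leaf, $p$ is a developing map of a flow-invariant affine structure. It is injective because the flow contracts each compact subset of the leaf into a small plaque. It is onto because the plaque at $x_t$ contains an affine ball of fixed radius, which $\varphi_{-t}$ expands uniformly. So the map is a diffeomorphism, and (2) holds.

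Conversely, assume (2). The tautological density defines a continuous density on $E^u$, which the flow multiplies by $e^t$. Hence $\lambda_{abs}=\lambda_{mme}$, and (1) follows from \eqref{alternative}.
\end{proof}

\subsection{The case where $I$ meets both bundles}

\begin{lemma}\label{cross ratio}
Let $p\ne p'$ lie on one strong stable leaf, with backward endpoints $\eta$ and $\eta'$. For $\xi\ne\eta,\eta'$, let $q\in W^u(p)$ and $q'\in W^u(p')$ have forward endpoint $\xi$. If $\xi$ is close enough to $\eta$ or to $\eta'$, then $q'\notin W^s(q)$.
\end{lemma}

\begin{proof}
Let $\xi\to\eta'$; the other case is symmetric. Then $q$ stays bounded. Let $q'_\tau$ correspond to the point of the geodesic from $\eta'$ to $\xi$ nearest to a fixed origin. It tends to infinity. By thinness of triangles, it stays at bounded distance from the backward orbit of $p'$ and from the forward orbit of $q$.

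By cocompactness, two points at bounded distance on one weak leaf lie on one strong leaf after a bounded time shift. Since $q'\in W^u(p')$, it follows that $\tau\to-\infty$. If $q'\in W^s(q)$, it also follows that $\tau\to+\infty$.
\end{proof}

\begin{lemma}\label{two-sided}
There are no bundles $J\subset B\subset I$ as in \eqref{JB}.
\end{lemma}

\begin{proof}
Suppose that there are. Being isotropic, they integrate to foliations of $U$ tangent to $\ker\alpha$. A \emph{line} will mean a geodesic of the flat connection on a leaf of $I$.

A line that is tangent to $E^u$ at one point stays in a strong unstable leaf. Indeed, the first integrals of $D$ have constant rank on an unstable plaque $W$. So each vector of $I\cap TW$ is the value of $X_y$ for a first integral $y$ that is constant on $W$, and $X_y$ is tangent to the Lagrangian $W$.

\emph{Step 1: a family of lines.} Choose a nonempty open set $U_0$ and a compact neighborhood $U_1\subset U$ of its closure. Say that a point has \emph{$t$-good future} if its orbit meets $U_0$ during $[t/2,t]$, and define \emph{$t$-good past} symmetrically.

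Take a typical $x=(\xi_0,\eta_0)$ and a typical $v\in B_x\cap E^u_x$. By backward recurrence to $U_0$, the line $\gamma_0(\lambda)=(\xi(\lambda),\eta_0)$ with velocity $v$ is defined in $U$ for all $\lambda\ge0$. It is unbounded in its leaf, since otherwise the backward flow would place an infinite half-line in a small flat chart.

Let $\mathbf B\subset J_x$ be a small closed ball. It parametrizes points $p(c)=(\xi_0,\eta(c))$ of the leaf of $J$ through $x$. By \ref{escape}, Fubini's theorem on leaves and the Borel--Cantelli lemma, we may assume the following for some $a>0$ and all large integers $t$. On any given bounded interval, the $\lambda$ for which $\gamma_0(\lambda)$ has $t$-good future are $e^{-at}$-dense. In $\mathbf B$, the $c$ for which $p(c)$ has $t$-good past are $e^{-at}$-dense.

Let $v(c)$ be the vector of $B\cap E^u$ at $p(c)$ that is congruent modulo $J$ to the parallel transport of $v$. It depends continuously on $c$. Let $\gamma_c$ be the line with this initial velocity. As long as all these lines are defined in $U$, the point $\gamma_c(\lambda)$ has affine coordinates $c+\lambda v(c)$, which lie in $\lambda v+J_x$. So it lies on the leaf of $J$ through $\gamma_0(\lambda)$, and
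\begin{equation}\label{quadrilateral}
\gamma_c(\lambda)\in W^u(p(c))\cap W^s(\gamma_0(\lambda)).
\end{equation}

We claim that the lines remain defined as long as $\xi(\lambda)$ avoids $\eta(\mathbf B)$. Suppose that they are all defined on $[0,\lambda_0)$, and that $\xi([0,\lambda_0])$ misses $\eta(\mathbf B)$. By \eqref{quadrilateral}, $\gamma_c(\lambda)$ is the point of $W^u(p(c))$ with forward endpoint $\xi(\lambda)$. So it extends to a H\"older map on $[0,\lambda_0]\times\mathbf B$. It is enough to show that every limit point $\gamma_c(\lambda_0)$ lies in $U$, since then all the lines extend beyond $\lambda_0$.

\emph{Step 2: translations.} Fix a complete system of first integrals of $D$ near $x$, and continue it along our simply connected family of lines. Its Hamiltonian flows commute. Composing them along a path from $x$ to $\gamma_c(\lambda)$ gives a germ $\psi_{c,\lambda}$ of a symplectic map between transversals, which does not depend on the path. It preserves $D$ and translates each leaf of $I$, so it also preserves $B$ and $J$. Let $G_k(c,\lambda)$ be its $k$-jet, viewed as a linear map between $k$-jets of functions. We need two estimates.

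First, if $\gamma_0(\lambda)$ has $t$-good future and $t$ is large, then
\begin{equation}\label{crude}
|G_k(c,\lambda)|\le Ce^{\Lambda_kt}\qquad\text{for all }c\in\mathbf B.
\end{equation}
To see this, follow first $\gamma_0$ and then the leaf of $J$. The first part lies in a fixed compact subset of $U$. The second has bounded stable diameter, so at some time $\tau\le t$ it lies in a small flat chart in $U_1$. There the translation is the exponential map of the connection, applied to a vector field with bounded value and with $k$-jet $O(e^{\Lambda_k\tau})$. Conjugating back by $\varphi_\tau$ gives \eqref{crude}.

Second, if $p(c)$ has $t$-good past and $t$ is large, then as a function of $\lambda\in[0,\lambda_0]$,
\begin{equation}\label{fine}
\|G_k(c,\cdot)\|_{C^r}\le C_{r,k}\,e^{\Lambda_kt}\qquad\text{for every }r.
\end{equation}
Put $\sigma_i=\varphi_{-i}\gamma_c$. Its diameter is $O(e^{-\chi i})$. For some $\tau\in[t/2,t]$, the curve $\sigma_\tau$ is a segment in a small flat chart in $U_1$, so its $C^r$ norms are bounded. In charts centered on the curves, split the time-one map into its linear part and a remainder vanishing to second order. By \ref{interpolation},
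\[
\|\sigma_{i-1}\|_{C^r}\le(e^{\Lambda}+C_re^{-\chi i})\,\|\sigma_i\|_{C^r}.
\]
The bounded number of steps in which the curve is not small costs only a constant factor. Hence $\|\sigma_i\|_{C^r}\le C_re^{\Lambda t}$, with $\Lambda$ independent of $r$.

At time $-\tau$ the jet of the translation is a polynomial in quantities of size $O(e^{\Lambda_kt})$ that do not depend on $\lambda$, with coefficients that are uniformly smooth in $\lambda$. Returning to time $0$ multiplies it by about $\tau$ matrices. Each of them is bounded and has $C^r$ norm $O(e^{\Lambda t})$. The product estimate in \ref{interpolation} gives \eqref{fine}.

\emph{Step 3: the limit points lie in $U$.} Let $p(c')$ have $t$-good past, and fix a small $\eps'>0$. Apply \eqref{net} to $G_k(c',\cdot)$, using \eqref{crude} at time $\eps't$ and \eqref{fine}. On $[0,\lambda_0]$ we get
\[
|G_k(c',\lambda)|\le C\bigl(e^{\Lambda_k\eps't}+e^{\Lambda_kt-ra\eps't}\bigr).
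\]
Since $r$ and $\eps'$ are arbitrary, $|G_k(c',\lambda_0)|\le e^{o(t)}$ for every $k$. The maps $\psi$ are symplectic, so their inverses obey the same bounds. Therefore every jet of $D$, $B$ and $J$ at $\gamma_{c'}(\lambda_0)$ has size at most $e^{o(t)}$.

Given $c\in\mathbf B$, choose such a $c'$ within $e^{-at}$ of $c$. By H\"older continuity, $\gamma_c(\lambda_0)$ is within $e^{-\eps t}$ of $\gamma_{c'}(\lambda_0)$ for a fixed $\eps>0$. The latter point lies on a $t$-good unstable plaque. For large $t$, Proposition~\ref{criterion} gives $\gamma_c(\lambda_0)\in U$. This proves the claim of Step 1.

\emph{Step 4: the contradiction.} Suppose that $\xi(\lambda)$ reaches $\eta(\mathbf B)$, first at a point $\eta(c)$. Then $c\ne0$, and \eqref{quadrilateral} just before that moment contradicts Lemma~\ref{cross ratio}. Otherwise \eqref{quadrilateral} holds for all $\lambda\ge0$. Since $\gamma_0$ is unbounded, $\xi(\lambda)$ accumulates at $\eta_0$, which contradicts Lemma~\ref{cross ratio} again.
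\end{proof}

\subsection{The case where $I$ lies in the stable bundle}

Here $D\supset E^s$, so first integrals of $D$ are locally functions on $\partial\Gamma$. We first show that their smoothness spreads along whole stable leaves.

\begin{lemma}\label{first integrals}
Let $F$ be a function on an open set $O\subset\partial\Gamma$. Suppose that $F\circ\xi$ is smooth near an open subset $P$ of a strong unstable leaf with $\xi(P)=O$. Then it is smooth on all of $\xi^{-1}(O)$.
\end{lemma}

\begin{proof}
The statement is local in $O$, so we may shrink $P$. Use transversal charts $(u,s)$ at points of $\varphi_tP$ in which this set is $\{s=0\}$ and the stable leaves are graphs $u=g_a(s)$ with $g_a(0)=a$. Let $\sum F_r(u)s^r$ be the Taylor series of $F\circ\xi$ in $s$.

The function $F_0$ is bounded in $C^\infty$ uniformly in $t$. By \ref{tame}, every $C^j$ norm of $F_r$ is $O(e^{\Lambda_rt})$. Differentiating the identity $F(g_a(s),s)=F_0(a)$ at $s=0$ expresses $F_r(a)$ through derivatives of $F_0,\dots,F_{r-1}$, with bounded coefficients. By induction on $r$ and \ref{interpolation}, every $C^j$ norm of every $F_r$ is at most $e^{o(t)}$.

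So the Taylor polynomial $\sum_{r<N}F_r(u)s^r$ has $C^j$ norms at most $e^{o(t)}$. Along each stable leaf it agrees with the constant $F_0(a)$ to order $N$. Hence it differs from $F\circ\xi$ by at most $e^{o(t)}|s|^N$.

Any other unstable plaque $P'$ over the same subset of $\partial\Gamma$ is $O(e^{-\chi t})$-close to $P$ at time $t$. Pull the approximation back to time $0$. For any $M$, on each ball of radius $e^{-\Lambda t}$ in $P'$, the function $F\circ\xi$ is within $O(e^{-Mt})$ of a function whose $j$-th derivative is $O(e^{(j+1)\Lambda t})$. So on each ball of radius $\rho=e^{-2\Lambda t}$ it is within $O(\rho^{(j-1)/2})$ of a polynomial of degree less than $j$. By Campanato's characterization of H\"older spaces, it is smooth along $P'$, locally uniformly in $P'$. Now apply \ref{journe}.
\end{proof}

\begin{lemma}\label{one-sided}
If $I\subset E^s$, then $D=E^s$.
\end{lemma}

\begin{proof}
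Suppose that $D\cap E^u\ne0$. Take a periodic orbit in $U$ and a lift $p=(\xi_1,\eta_1)$ of one of its points. Then $W^u(p)\subset U$. Let $\gamma\in\Gamma$ fix the orbit of $p$ and contract $\partial\Gamma\setminus\{\eta_1\}$ to $\xi_1$. It acts as a contraction on the local leaf space of $D$ at $p$. The direct limit of this contraction is a manifold $Y_1$ of dimension $\dim I>0$.

By equivariance, the local projection extends to a map $F_1\colon\partial\Gamma\setminus\{\eta_1\}\to Y_1$. It is a submersion on $W^u(p)$, with fibers tangent to $D\cap E^u$. No component of a fiber is compact, since a power of $\gamma$ would send it into the interior of a foliation box. So every component accumulates at $\eta_1$.

Construct $F_2$ in the same way from a periodic orbit with $\eta_2\ne\eta_1$. By Lemma~\ref{first integrals}, $F_2\circ\xi$ is smooth on its whole domain. Its differential annihilates $D$ near the unstable leaf used to define it. Since $D\supset E^s$ is integrable on transversals, the same holds along every weak stable leaf contained in $U$, and almost every leaf is. By continuity it holds throughout $U$. Hence $F_2$ is locally constant on the fibers of $F_1$, away from $\eta_2$.

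Let $\xi\ne\eta_1$ satisfy $F_1(\xi)\ne F_1(\eta_2)$. The component of its fiber avoids $\eta_2$ and accumulates at $\eta_1$, where $F_2$ is continuous. So $F_2(\xi)=F_2(\eta_1)$. Such points $\xi$ are dense, so $F_2$ is constant. This is impossible for a submersion onto an open subset of a manifold of positive dimension.
\end{proof}

\begin{thebibliography}{DSLVY20}

\bibitem[BFL92]{BFL} Y. Benoist, P. Foulon, and F. Labourie. Flots d'Anosov \`a distributions stable et instable diff\'erentiables. \emph{J. Amer. Math. Soc.}, 5:33--74, 1992.

\bibitem[BCG95]{BCG} G. Besson, G. Courtois, and S. Gallot. Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative. \emph{Geom. Funct. Anal.}, 5:731--799, 1995.

\bibitem[BKRH19]{BKRH} J. Bochi, A. Katok, and F. Rodriguez Hertz. Flexibility of Lyapunov exponents. arXiv:1908.07891.

\bibitem[BR75]{BR} R. Bowen and D. Ruelle. The ergodic theory of Axiom A flows. \emph{Invent. Math.}, 29:181--202, 1975.

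\bibitem[DSLVY20]{DSLVY} J. De Simoi, M. Leguil, K. Vinhage, and Y. Yang. Entropy rigidity for 3D conservative Anosov flows and dispersing billiards. \emph{Geom. Funct. Anal.}, 30:1337--1369, 2020.

\bibitem[Erc19]{E} A. Erchenko. Flexibility of Lyapunov exponents with respect to two classes of measures on the torus. arXiv:1909.11457.

\bibitem[Fla95]{Flaminio} L. Flaminio. Local entropy rigidity for hyperbolic manifolds. \emph{Comm. Anal. Geom.}, 3:555--596, 1995.

\bibitem[Fou94]{FoulonNS} P. Foulon. Feuilletages des sph\`eres et dynamiques Nord--Sud. \emph{C. R. Acad. Sci. Paris S\'er. I}, 318, 1994.

\bibitem[Fou01]{Foulon} P. Foulon. Entropy rigidity of Anosov flows in dimension three. \emph{Ergodic Theory Dynam. Systems}, 21:1101--1112, 2001.

\bibitem[Gab81]{Gabber} O. Gabber. The integrability of the characteristic variety. \emph{Amer. J. Math.}, 103:445--468, 1981.

\bibitem[Ghy93]{Ghys} \'E. Ghys. Rigidit\'e diff\'erentiable des groupes fuchsiens. \emph{Publ. Math. IH\'ES}, 78:163--185, 1993.

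\bibitem[Gog26]{Gogolev} A. Gogolev. Higher-order asymptotic formulae for periodic orbits of 3-dimensional volume-preserving Anosov flows and the Foulon conjecture. arXiv:2610.31823.

\bibitem[GRH23]{GRH} A. Gogolev and F. Rodriguez Hertz. Smooth rigidity for very non-algebraic expanding maps. \emph{J. Eur. Math. Soc.}, 25, 2023.

\bibitem[Gro88]{Gromov} M. Gromov. Rigid transformations groups. In \emph{G\'eom\'etrie diff\'erentielle (Paris, 1986)}, pages 65--139. Hermann, 1988.

\bibitem[Gui68]{Guillemin} V. Guillemin. A Jordan--H\"older decomposition for a certain class of infinite dimensional Lie algebras. \emph{J. Differential Geom.}, 2:313--345, 1968.

\bibitem[GK98]{GK} M. Guysinsky and A. Katok. Normal forms and invariant geometric structures for dynamical systems with invariant contracting foliations. \emph{Math. Res. Lett.}, 5:149--163, 1998.

\bibitem[Hum24]{Humbert} T. Humbert. Katok's entropy conjecture near real and complex hyperbolic metrics. arXiv:2409.11197.

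\bibitem[Jou88]{Journe} J.-L. Journ\'e. A regularity lemma for functions of several variables. \emph{Rev. Mat. Iberoamericana}, 4:187--193, 1988.

\bibitem[KS17]{KS} B. Kalinin and V. Sadovskaya. Normal forms for non-uniform contractions. \emph{J. Mod. Dyn.}, 11:341--368, 2017.

\bibitem[Kat82]{Katok} A. Katok. Entropy and closed geodesics. \emph{Ergodic Theory Dynam. Systems}, 2:339--365, 1982.

\bibitem[LMM86]{LMM} R. de la Llave, J. M. Marco, and R. Moriy\'on. Canonical perturbation theory of Anosov systems and regularity results for the Liv\v sic cohomology equation. \emph{Ann. of Math.}, 123:537--611, 1986.

\bibitem[Mos56]{Mostow} G. D. Mostow. Fully reducible subgroups of algebraic groups. \emph{Amer. J. Math.}, 78:200--221, 1956.

\bibitem[Ope26]{OpenAI} OpenAI. Entropy equality and local symmetry in negative curvature. Preprint, September 2026, \texttt{github.com/openai/math}.

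\bibitem[TZ23]{TZ} M. Tsujii and Z. Zhang. Smooth mixing Anosov flows in dimension three are exponentially mixing. \emph{Ann. of Math.}, 197:65--158, 2023.

\end{thebibliography}

\end{document}
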